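\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\tG}{\widetilde{\Gamma}}
\newcommand{\eps}{\varepsilon}
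\newcommand{\leg}[2]{\left(\frac{#1}{#2}\right)}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\trd}{trd}
\DeclareMathOperator{\nrd}{nrd}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}

\begin{document}

\title{Counting superspecial primes with prescribed splitting for QM abelian surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Chen showed that a genus $2$ Jacobian with quaternionic multiplication of discriminant $6$ has infinitely many superspecial primes, provided that its field of moduli has a real embedding and that certain conditions hold at $2$ and $3$. We show that these primes can be made to satisfy any finite number of quadratic residue conditions from an explicit family. The number of such primes up to $x$ is at least $(\log x)^{2-\eps}$ for all $x$ outside a very sparse sequence of intervals. The result is unconditional, has no local hypotheses, and holds in every discriminant. In discriminant $1$ it gives, for every elliptic curve over $\bQ$ and every $n$, infinitely many supersingular primes $p$ such that $-p$ is a square modulo $n$.
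\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}

By the work of Elkies \cite{Elk87,Elk89}, an elliptic curve over a number field with a real place has infinitely many supersingular primes. For abelian surfaces with quaternionic multiplication (QM) of discriminant $6$, the analogous statement is due to Baba and Granath \cite{BG} when the field of moduli is $\bQ$, and to Chen \cite{Che25} when it has a real embedding. Both results impose conditions at $2$ and $3$. Chen \cite{Che26} has since treated Shimura curves of arbitrary genus, for algebras split at all finite places of certain totally real fields other than $\bQ$. Under GRH, that paper finds $\gg\log\log x$ supersingular primes up to $x$.

It is natural to ask which primes occur, and how many. Li, Mantovan, Pries and Tang \cite{LMPT} record the problem of imposing a congruence condition as open even for elliptic curves; results on average over curves are in \cite{Wal}. As for the number, Fouvry and Murty \cite{FM} proved that an elliptic curve over $\bQ$ has at least $(\log\log\log x)^{1-o(1)}$ supersingular primes up to $x$, and $\gg\log\log x$ of them for arbitrarily large $x$. The latter bound holds for all large $x$ under GRH \cite{Elk87}. We strengthen the theorem of \cite{Che25} in both directions at once.

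\subsection{The main result}

Call a rational prime $p$ \emph{superspecial} for an abelian surface over $\Qb$ if the surface has good and superspecial reduction at some place above $p$. This notion is invariant under Galois conjugation. In the setting of \cite{Che25} we obtain the following.

\begin{theorem}\label{thm:special}
Suppose that the Jacobian of a genus $2$ curve over $\Qb$ carries an action of the maximal quaternion order of discriminant $6$, and that the field of moduli $L$ of the curve has a real embedding. There is a positive integer $R$, equal to $24$ if $L=\bQ$, with the following property. For any primes $q_1,\dots,q_n\equiv\pm1\pmod R$, the Jacobian has infinitely many superspecial primes $p$ with
\[\leg{-p}{q_1}=\dots=\leg{-p}{q_n}=1.\]
The number of such $p\le x$ satisfies both bounds of Theorem \ref{thm:main}. In particular, for every $\eps>0$ it is at least $(\log x)^{2-\eps}$ for arbitrarily large $x$.
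\end{theorem}

For the general statement, let $\Lambda$ be a maximal order in an indefinite quaternion algebra $B$ over $\bQ$ of discriminant $\Delta\ge1$. Let $A$ be an abelian surface over $\Qb\subset\bC$ with $\End(A)=\Lambda$, and let $G_A$ be the group of $\sigma\in\Gal(\Qb/\bQ)$ for which $A^\sigma$ is isogenous to $A$. For $\sigma\in G_A$, the Skolem--Noether theorem shows that $\Hom_\Lambda(A^\sigma,A)$ is infinite cyclic. A generator has degree $n^2$ for some $n\ge 1$, and we write $e(\sigma)$ for the squarefree part of $n$. The set
\[\cD=\{e(\sigma):\sigma\in G_A\}\]
is a finite group under multiplication modulo squares. If complex conjugation belongs to $G_A$, we denote its image in $\cD$ by $d$. We write $\log_k$ for the $k$-fold iterated logarithm.

\begin{theorem}\label{thm:main}
Assume either that $\Delta>1$ and $A$ is isogenous to its complex conjugate, or that $\Delta=1$ and $A=E^2$ with $j(E)\in\bR$. Let $\Sigma$ be any finite set of primes $q$ such that $d$ is a square in $\bQ_q$ and $q$ divides no element of $\cD$. Let $\pi_\Sigma(x)$ count the superspecial primes $p\le x$ of $A$ such that, for some $e\in\cD$, every $q\in\Sigma$ splits in $\bQ(\sqrt{-ep})$.
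\begin{enumerate}
\item For every $\eps>0$ there are a constant $C$ and a finite or infinite increasing sequence $(x_i)$ with $x_{i+1}\ge\exp(x_i^{1/4})$ such that
\[\pi_\Sigma(x)\ge(\log x)^{2-\eps}\]
for all large $x$ outside the intervals $\log_2x_i\le\log_2x\le C(\log_2x_i)(\log_3x_i)^2$. In particular, the values of $\log_3x$ in $[0,T]$ at which this inequality fails form a set of measure $O(\log T)$ as $T\to\infty$.
\item There is $c>0$ such that for all large $x$, without exception,
\[\pi_\Sigma(x)\ge\exp\left(\frac{c\log_2x}{(\log_3x)^2}\right).\]
\end{enumerate}
\end{theorem}

The primes allowed in $\Sigma$ have density $1/2$ if $\Delta>1$. For an elliptic curve over $\bQ$ all primes are allowed, and we get the following.

\begin{cor}\label{cor:ell}
Let $E$ be an elliptic curve over $\bQ$ and let $n\ge1$. The number of supersingular primes $p\le x$ of $E$ such that $-p$ is a square modulo $n$ satisfies both bounds of Theorem \ref{thm:main}. In particular, $E$ has infinitely many supersingular primes $p\equiv23\pmod{24}$. Also, infinitely many primes are simultaneously supersingular for $E$ and for any given finite set of CM elliptic curves.
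\end{cor}

The proof rests on Elkies' idea of playing the signs at real CM points against quadratic reciprocity. In place of a coordinate we use a function $g$ whose divisor is built from Hecke translates of the given point. This device appears in \cite[\S3]{Che26}, where it is credited to a suggestion of Lam. We evaluate $g$ on CM cycles with multiplication by $\sqrt{-m}$, where $m$ has many prime factors.

Two of these factors make $\sqrt{-m}$ generate an extension of the field of a CM point that is unramified at all finite places and split at all bad ones. No intersection number at a bad prime then has to be computed. Each further factor imposes a quadratic condition on the superspecial prime that reciprocity produces. Some of these conditions give the splitting of $\Sigma$, and the rest exclude the small superspecial primes. The main point is that the sign at infinity can still be controlled after all these factors have been inserted. Finally, a large prime can be produced by only a few values of $m$, because these values are represented by binary forms of large discriminant. The limits of the result are stated in Remark \ref{rem:final}.

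\subsection{Notation and conventions}

Until the proof of Theorem \ref{thm:main} is complete, $A$ and $\Sigma$ are as in that theorem. Note that $d=1$ if $\Delta=1$. A \emph{QM surface} is an abelian surface with an action of $\Lambda$. Homomorphisms between QM surfaces are $\Lambda$-linear, and the \emph{norm} of an isogeny is the square root of its degree. The norm of an element of $B$ is its reduced norm. An element of a lattice is \emph{primitive} if it is not divisible there by any prime. Constants may depend on $A$, $\Sigma$ and $\eps$, and are not claimed to be effective.

\section{Preliminaries}

\subsection{The Shimura curves}

We recall some standard facts, for which see \cite[Chapters 30 and 43]{Voi} and \cite{Buz}. Let $N$ be squarefree and prime to $\Delta$, and let $\cO\subset\Lambda$ be an Eichler order of level $N$. Let $X_0/\bQ$ be the coarse moduli curve of QM surfaces with a $\Lambda$-stable subgroup isomorphic to $(\bZ/N\bZ)^2$. The same moduli problem gives a normal model $\cX_0$ over $\bZ[1/\Delta N]$.

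Identify $B\otimes\bR$ with $M_2(\bR)$. Its units act on the upper half plane $\cH$, an element $\gamma$ of negative norm acting by $\tau\mapsto\gamma\bar\tau$. Then $X_0(\bC)=\cO^1\backslash\cH$, and the surface attached to $\tau$ is $A_\tau=\bC^2/\Lambda\binom{\tau}{1}$. The endomorphisms of $A_\tau$ that preserve the level structure correspond to the elements of $\cO$ having $\binom\tau1$ as an eigenvector, and they act on $\bC^2$ by scalars. The surfaces $A_\tau$ and $A_{\tau'}$ are isogenous exactly when $\tau'\in B^\times\tau$. Complex conjugation on $X_0(\bC)$ is induced by any unit of $\cO$ of norm $-1$.

For $e\mid\Delta N$, the Atkin--Lehner involution $w_e$ is defined over $\bQ$. It is induced by an element of $\cO$ of norm $e$ that normalizes $\cO$. The surfaces at $z$ and $w_ez$ are linked by an isogeny of norm $e$.

\begin{lemma}\label{lem:descent}
One can choose $N$ so that every element of $\cD$ divides $\Delta N$, every prime factor of $N$ divides an element of $\cD$, and the curve
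\[X=X_0/\{w_e:e\in\cD\}\]
has a point $P\in X(\Qb)$ that is fixed by $G_A$ and whose surfaces are isogenous to $A$.
\end{lemma}

\begin{proof}
We use the following theorem of Elkies \cite{Elk04} for $\Delta=1$ and of Guitart and Molina \cite{GM} for $\Delta>1$. If a QM surface without CM is isogenous to all its conjugates over a number field $K$, then for some squarefree $N$ it is isogenous to the surface of a point $\widetilde P\in X_0(\Qb)$ whose image in the full Atkin--Lehner quotient is $K$-rational.

Take for $K$ the fixed field of $G_A$. For $\sigma\in G_A$ we get $\sigma\widetilde P=w_e\widetilde P$ for some $e\mid\Delta N$. Since $e(\sigma)$ is an isogeny invariant, $e=e(\sigma)$. It remains to forget the level structure at the primes that divide no element of $\cD$.
\end{proof}

Fix such $N$, $X$ and $P$. Let $\tG\subset B^\times/\bQ^\times$ be generated by $\cO^\times$ and the elements inducing $w_e$ for $e\in\cD$. Each element of $\tG$ has a representative in $\cO$ of norm $\pm e$ with $e\in\cD$, unique up to sign. If $\Gamma$ is the subgroup of positive norm, then $X(\bC)=\Gamma\backslash\cH$.

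The image of $\tau$ in $X$ is real exactly when $\tau$ is fixed by an element of $\tG\smallsetminus\Gamma$. Such an element is the reflection in a geodesic, which we call its \emph{mirror}. Its representative $u$ has trace zero and satisfies $u^2\in\cD$. Let $\cU$ be the set of elements $u\in\cO$ of trace zero that represent an element of $\tG$ and satisfy $u^2=d$.

The point $P$ is real. Choose $\xi_0\in\cH$ above it. The reflection $u_0$ fixing $\xi_0$ gives an isogeny of norm $u_0^2$ between $A_{\xi_0}$ and its complex conjugate, so $u_0\in\cU$. As $A$ has no CM, the stabilizer of $\xi_0$ in $B^\times/\bQ^\times$ is $\{1,u_0\}$. The existence of $u_0$ shows that $d$ is not a square at any prime dividing $\Delta$. Hence $d=1$ if and only if $\Delta=1$, and no prime of $\Sigma$ divides $\Delta N$.

\subsection{CM points}

For $v\in B\otimes\bR$ of trace zero and positive norm, let $\tau_v$ be its fixed point in $\cH$. For $m\ge1$, let $Z(m)\subset X(\Qb)$ be the image of
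\[\{\tau_v: v\in\cO\text{ primitive},\ \trd v=0,\ \nrd v=m\}.\]
These are the points whose endomorphism ring, level structure included, has a primitive element of square $-m$. So $Z(m)$ is Galois stable. The endomorphism ring has discriminant $-m$ or $-4m$, and Eichler's count of optimal embeddings gives
\begin{equation}\label{eq:degree}
\#Z(m)\ll m^{1/2+\eps}.
\end{equation}

If $m>4\Delta N$, these $\tau_v$ have trivial stabilizer in $\Gamma$. Indeed, if a nonscalar $\gamma\in\cO$ of norm $e\in\cD$ fixes $\tau_v$, then $2\gamma-\trd\gamma$ is a nonzero integer multiple of $v$ of norm at most $4e$.

All our quadratic conditions come from the next observation.

\begin{lemma}\label{lem:matrix}
Let $q$ be a prime and let $v,\gamma\in M_2(\bZ_q)$. Suppose that $v$ has trace zero, $v\not\equiv0\pmod q$ and $q^a\mid\det v$. If $\gamma v=\kappa v\gamma$ with $\kappa=\pm1$, then $\kappa\det\gamma$ is a square modulo $q^a$.
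\end{lemma}

\begin{proof}
Modulo $q^a$ we have $v^2=0$, and the elementary divisors of $v$ are $1$ and $0$. So the kernel and image of $v$ on $(\bZ/q^a\bZ)^2$ are the same free summand of rank one, and $v$ maps the quotient isomorphically onto this summand. If $\gamma$ acts by $b$ on the quotient, it acts by $\kappa b$ on the summand. Thus $\det\gamma\equiv\kappa b^2$.
\end{proof}

\subsection{The function $g$}\label{sec:g}

Fix a prime $r\notin\Sigma$ with $r\nmid2\Delta N$ and $r=a^2-db^2$ for some $a,b\in\bZ$. The following construction is that of \cite[\S3]{Che26}. Property (3) depends on our choice of $P$.

\begin{lemma}\label{lem:g}
There are a function $g\in\bQ(X)^\times$ and a point $\xi$ on the mirror of $u_0$ such that:
\begin{enumerate}
\item every zero or pole of $g$ is a point of $X$ whose surfaces are isogenous to a Galois conjugate of $A$;
\item as a function on $\cH$, $g$ has a simple zero at $\xi$;
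\item if $\gamma\in B^\times$ normalizes $\cO\otimes\bZ_r$ and $\gamma\xi$ is a zero or pole of $g$, then $\gamma\in\tG$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $f_1\in\bZ[T]$ be a monic polynomial that annihilates the Hecke operator $T_r$ on the Jacobian of the smooth completion of $X$. Put $f=(T-r-1)f_1$ and $n=\deg f$. Applying $f(T_r)$ to the sum of the distinct Galois conjugates of $P$ gives a principal divisor defined over $\bQ$. By Hilbert's Theorem 90 it is the divisor of some $g\in\bQ(X)^\times$, and (1) holds.

By Lemma \ref{lem:descent}, the only conjugate of $P$ in the isogeny class of $A$ is $P$ itself. So the part of the divisor in this class is $f(T_r)P$. Since $P$ has no CM, its $r$-isogeny tree embeds in $X(\Qb)$. Each vertex at distance $n$ from $P$ therefore has multiplicity one. The element $\alpha=a+bu_0$ has norm $r$ and trace prime to $r$, so $\alpha^n\notin r\cO$. Hence $\xi=\alpha^n\xi_0$ lies above such a vertex. It is fixed by $u_0$, and $\cH\to X(\bC)$ is unramified there. This proves (2).

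In (3), the image of $\gamma\xi$ occurs in some $T_r^iP$. So $\gamma\xi=\gamma_1\beta\xi_0$ with $\gamma_1\in\Gamma$ and $\beta\in\cO$ of norm $r^i$. Up to scalars, $\gamma$ is then $\gamma_1\beta\alpha^{-n}$ or $\gamma_1\beta\alpha^{-n}u_0$. Thus $\beta\alpha^{-n}\in\cO[1/r]^\times$ normalizes $\cO\otimes\bZ_r\simeq M_2(\bZ_r)$, and so lies in $r^{\bZ}\cO^\times$.
\end{proof}

For each point of $X_0(\Qb)$ above a zero or pole of $g$, fix an isogeny from its surface to a conjugate of $A$. Let $\cB$ be a finite set of primes containing $\Sigma$, the divisors of $2r\Delta N$, the divisors of the degrees of these isogenies, and the primes at which the divisor of $g$ on $\cX_0$ has a vertical component.

The function $g$ has no zero or pole at a CM point, so we may define
\[g(Z(m))=\prod_{z\in Z(m)}g(z)\in\bQ^\times.\]

\subsection{Real CM points}\label{sec:real}

For $u\in\cU$ put $M_u=\{v\in\cO:uv=-vu\}$. This is a lattice of rank two consisting of elements of trace zero, and it is a left $\bZ[u]$-module. Over $\bQ$ its norm form is a multiple of $a^2-db^2$. If $\ell\nmid2\Delta N$, then $M_u\otimes\bZ_\ell$ is the orthogonal complement of the unimodular lattice $\bZ_\ell[u]$ in $M_2(\bZ_\ell)$, so it is unimodular.

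Let $\Pi$ be the product of the primes in $\cB$. Choose primes
\begin{equation}\label{eq:nu}
\nu_1\equiv-1\pmod{8\Pi},\qquad\nu_2\equiv-1\pmod{8\Pi\nu_1}.
\end{equation}
Every element of $\cD$ is a square modulo $\nu_1$ and $\nu_2$. For each $e\in\cD\smallsetminus\{1,d\}$ choose a prime $q_e\notin\cB$ with $\leg d{q_e}=1$ and $\leg e{q_e}=-1$. Let $\Sigma'$ consist of $\Sigma$, $\nu_1$, $\nu_2$ and the $q_e$.

For $q\in\Sigma'$ the lattice $M_{u_0}\otimes\bZ_q$ has a primitive isotropic vector, because $d$ is a square in $\bQ_q$. Choose a vector of positive norm in the indefinite lattice $M_{u_0}$ that is congruent to such a vector modulo $q^3$ for each $q\in\Sigma'$, and whose norm is prime to $r$. Dividing by its content gives a primitive $v_1\in M_{u_0}$ whose norm $m_1>0$ satisfies
\begin{equation}\label{eq:m1}
r\nmid m_1,\qquad q^3\mid m_1\quad\text{for all }q\in\Sigma'.
\end{equation}
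In particular $m_1>4\Delta N$. We keep $m_1$ fixed from now on.

Let $\cP(m)$ be the set of $\tG$-conjugacy classes of pairs $(u,\pm v)$ with $u\in\cU$ and $v\in M_u$ primitive of norm $m$.

\begin{lemma}\label{lem:realpoints}
If $m_1\mid m$, then $(u,\pm v)\mapsto\tau_v$ identifies the quotient of $\cP(m)$ by $u\mapsto-u$ with the set of real points of $Z(m)$.
\end{lemma}

\begin{proof}
Let $v\in\cO$ be primitive of trace zero and norm $m$. A reflection $u$, with $u^2=e\in\cD$, fixes $\tau_v$ exactly when $uvu^{-1}=\pm v$. The sign must be negative, since $\bQ(v)$ has no element of negative norm. If $e\notin\{1,d\}$, Lemma \ref{lem:matrix} would make $e$ a square modulo $q_e$. If $e=1$, then $B$ is split and $d=1$. So in every case $u\in\cU$ and $v\in M_u$.

The point $\tau_v$ determines $\pm v$. It also determines $\pm u$, because its stabilizer in $\Gamma$ is trivial. Finally, its orbits under $\Gamma$ and $\tG$ coincide, because $u$ fixes it.
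\end{proof}

For such a pair and $t\in\bR$, let $\tau_{u,v}(t)$ be the fixed point of
\[\left(\cosh t+\frac{u}{\sqrt d}\sinh t\right)v.\]
This parametrizes the mirror of $u$ at constant speed, compatibly with conjugation by $B^\times$. The function $g$ is real on the mirror. Away from a discrete set of $t$ we define
\[\Psi(t)=\#\{(u,\pm v)\in\cP(m_1):g(\tau_{u,v}(t))<0\}\bmod2.\]
If $\ell=a^2-db^2$ is prime, with $a,b\in\bZ$ and $a>0$, we call
\[t=\frac12\log\frac{a+b\sqrt d}{a-b\sqrt d}\]
an \emph{angle} of $\ell$. Then $a\pm bu=\sqrt\ell\,(\cosh t\pm\frac{u}{\sqrt d}\sinh t)$. For $d=1$, every odd prime $\ell$ has the angle $\frac12\log\ell$.

\begin{lemma}\label{lem:signformula}
Let $\ell_0,\dots,\ell_j$ be distinct primes not dividing $2\Delta Nm_1$, with angles $t_0,\dots,t_j$. Then $g(Z(m_1\ell_0\cdots\ell_j))<0$ if and only if
\[\sum\Psi(t_0\pm t_1\pm\dots\pm t_j)=1\quad\text{in }\bZ/2\bZ,\]
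where the sum is over all $2^j$ choices of signs.
\end{lemma}

\begin{proof}
Let $\ell_i=a_i^2-db_i^2$ give the angle $t_i$, and let $u\in\cU$. The module $M_u\otimes\bZ_{\ell_i}$ is free of rank one over $\bZ_{\ell_i}[u]\simeq\bZ_{\ell_i}\times\bZ_{\ell_i}$. Its norm form is a unit times the product of the two coordinates. A vector whose norm has valuation one is therefore divisible by exactly one of $a_i+b_iu$ and $a_i-b_iu$. At all other primes these two elements are units. It follows that
\[\big((u,\pm v),(\epsilon_i)\big)\longmapsto\Big(u,\ \pm\prod_{i=0}^j(a_i+\epsilon_ib_iu)\,v\Big)\]
is a bijection $\cP(m_1)\times\{\pm1\}^{j+1}\to\cP(m_1\ell_0\cdots\ell_j)$.

Replacing $u$ by $-u$ on the right changes the signs of $u$ and of all the $\epsilon_i$ on the left. By Lemma \ref{lem:realpoints}, each real point is thus obtained exactly once if we require $\epsilon_0=1$. The point obtained is the image of $\tau_{u,v}(\sum\epsilon_it_i)$. As these are CM points, all terms in the statement are defined. The nonreal points contribute a positive factor to the product.
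\end{proof}

\begin{lemma}\label{lem:jump}
There are $t_*\in\bR$ and $0<\eta\le\frac12$ such that $\Psi$, where defined, takes one constant value on $(t_*-\eta,t_*)$ and the other on $(t_*,t_*+\eta')$. Here $\eta'=\eta$ if $d>1$, and $\eta'=\infty$ if $d=1$.
\end{lemma}

\begin{proof}
Define $t_*$ by $\tau_{u_0,v_1}(t_*)=\xi$. By Lemma \ref{lem:g}(2), the contribution of $(u_0,\pm v_1)$ to $\Psi$ jumps at $t_*$. We claim that no other class contributes a jump there.

Suppose that $(u,\pm v)\in\cP(m_1)$ and that $\tau_{u,v}(t_*)$ is a zero or pole of $g$. Both $(u,v)$ and $(u_0,v_1)$ are anticommuting generators of $B$ with squares $d$ and $-m_1$. By Skolem--Noether, some $\gamma\in B^\times$ conjugates $(u_0,v_1)$ to $(u,v)$, and then $\tau_{u,v}(t_*)=\gamma\xi$. As $r\nmid2dm_1$, each of the two pairs generates $\cO\otimes\bZ_r$. So $\gamma$ normalizes this ring, and $\gamma\in\tG$ by Lemma \ref{lem:g}(3). This proves the claim, and the lemma for $d>1$.

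If $d=1$, each mirror joins two cusps. Since $g$ is meromorphic at the cusps, $\Psi$ has only finitely many jumps. We replace $t_*$ by the last one.
\end{proof}

\begin{lemma}\label{lem:negative}
In Lemma \ref{lem:signformula}, let $j\ge1$ and $T=t_1+\dots+t_j$. Suppose that for some $0<\delta\le\eta$ we have
\[t_1,\dots,t_j\ge\delta,\qquad2T<\eta',\qquad t_*-\delta<t_0-T<t_*.\]
Then $g(Z(m_1\ell_0\cdots\ell_j))<0$.
\end{lemma}

\begin{proof}
The argument $t_0-T$ lies in $(t_*-\eta,t_*)$. The other $2^j-1$ arguments lie in $(t_*,t_*+\eta')$, and their number is odd.
\end{proof}

\section{Integral model and intersections at inert primes}

In this section we attach a superspecial prime to each multiple $m$ of $m_1$ with $g(Z(m))<0$. We then bound its size, and the number of $m$ that can lead to it.

We use the following dichotomy for a QM surface over $\overline{\bF}_p$ with $p\nmid\Delta$; see \cite{Rib}. Either it is ordinary and its ring of $\Lambda$-linear endomorphisms is an imaginary quadratic order, or it is superspecial and that ring is a maximal order in the definite quaternion algebra of discriminant $p\Delta$.

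\subsection{Frobenius and reciprocity}

Let $z\in Z(m)$, with residue field $\bQ(z)$. Let $A_z$ be the surface of a point of $X_0$ above $z$, and let $v$ be a primitive endomorphism of this point with $v^2=-m$. Let $\fP$ be a place of $\Qb$ above a prime $p\nmid\Delta N$, and let $w$ be its restriction to $\bQ(z)$. The CM surface $A_z$ has good reduction at $\fP$, and we denote reduction by a bar.

\begin{lemma}\label{lem:frob}
Let $\sigma\in\Gal(\Qb/\bQ(z))$ be a Frobenius element at $\fP$, and put $\kappa=\sigma(\sqrt{-m})/\sqrt{-m}$. There are $e\in\cD$ and $\varphi\in\End_\Lambda(\bar A_z)$ of norm $e\Nm w$ such that $\varphi\bar v=\kappa\bar v\varphi$. Moreover, $\kappa e\Nm w$ is a square modulo every prime power $q^a\mid m$ with $q\nmid p\Delta N$.
\end{lemma}

\begin{proof}
Since $\sigma z=z$, there is an isogeny $\psi:A_z^\sigma\to A_z$ of norm $e\in\cD$. The field $\End_\Lambda(A_z)\otimes\bQ=\bQ(v)$ acts faithfully by scalars on the Lie algebra. If $v$ acts by $\sqrt{-m}$, then $\psi v^\sigma\psi^{-1}$ acts by $\sigma(\sqrt{-m})$. So $\psi v^\sigma=\kappa v\psi$.

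The reduction of $(A_z^\sigma,v^\sigma)$ is the twist of $(\bar A_z,\bar v)$ by the $\Nm w$-th power map. We take for $\varphi$ the relative Frobenius isogeny to this twist, followed by $\bar\psi$.

For $q\nmid p\Delta N$, the $\Lambda$-linear endomorphisms of the Tate module $T_q\bar A_z=T_qA_z$ form a ring $M_2(\bZ_q)$, and the determinant extends the norm. The matrix of $v$ is nonzero modulo $q$, since otherwise $v/q$ would be an endomorphism preserving the level structure. Now apply Lemma \ref{lem:matrix}.
\end{proof}

\begin{lemma}\label{lem:unramified}
If $m_1\mid m$, then $\bQ(z)(\sqrt{-m})/\bQ(z)$ is unramified at every finite place and split at every place above $\cB$. Every inert place has odd residue degree over $\bQ$.
\end{lemma}

\begin{proof}
Modulo $\nu_i$, the elements of $\cD$ are squares and $-1$ is not. So Lemma \ref{lem:frob} gives $\kappa=\leg{\Nm w}{\nu_i}$ for almost all $w$. By the Chebotarev density theorem,
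\[\bQ(z)(\sqrt{-m})=\bQ(z)(\sqrt{-\nu_1})=\bQ(z)(\sqrt{-\nu_2}).\]
The field $\bQ(\sqrt{-\nu_i})$ has discriminant $-\nu_i$, so the extension can ramify at no finite place. The primes of $\cB$ split in $\bQ(\sqrt{-\nu_1})$ by \eqref{eq:nu}. At an inert place, one of the integers $-\nu_1,-\nu_2$ is a nonsquare unit in the residue field. This forces the residue degree to be odd.
\end{proof}

Fix one place $\fP_p$ of $\Qb$ above each prime $p$.

\begin{prop}\label{prop:prime}
Let $m_1\mid m$ and $g(Z(m))<0$. There is a superspecial prime $p=p(m)\notin\cB$ of $A$ with the following properties.
\begin{enumerate}
\item For some $e\in\cD$, the integer $-ep$ is a square modulo every prime power $q^a\mid m$ with $q\nmid p\Delta N$. In particular $p$ is counted by $\pi_\Sigma$.
\item For every $\eps>0$ we have $\log p\ll m^{1/2+\eps}$.
\item The integer $m$ is represented by one of $O(1)$ positive definite integral binary quadratic forms, which depend on $p$ but not on $m$. The discriminant of each has odd valuation at $p$.
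\end{enumerate}
\end{prop}

\begin{proof}
Some $z\in Z(m)$ has $\Nm_{\bQ(z)/\bQ}g(z)<0$. The Hilbert symbol $(-m,g(z))$ is then $-1$ at an odd number of real places of $\bQ(z)$. By reciprocity it is $-1$ at some finite place $w$, lying above a prime $p$. By Lemma \ref{lem:unramified}, the place $w$ is inert, $g(z)$ has odd valuation at $w$, $p\notin\cB$, and $\Nm w=p^f$ with $f$ odd. After conjugating $z$ we may assume that $\fP_p$ induces $w$.

Lemma \ref{lem:frob} now applies with $\kappa=-1$. So $\End_\Lambda(\bar A_z)$ is not commutative, and $\bar A_z$ is superspecial. Since $g(z)$ is not a unit at $\fP_p$, the reduction of our lift of $z$ lies on the divisor of $g$ in $\cX_0$. This divisor is horizontal at $p$. Hence
\begin{equation}\label{eq:meet}
\bar A_z\simeq\bar A_y
\end{equation}
for one of the finitely many $y\in X_0(\Qb)$ above the zeros and poles of $g$. The surface $A_y$ has an isogeny of degree prime to $p$ to a conjugate of $A$. So $p$ is superspecial for $A$.

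(1) The first assertion follows from Lemma \ref{lem:frob}, because $f$ is odd. For $q\in\Sigma$ we have $q^3\mid m$ and $q\nmid p\Delta N$. The $q$-adic unit $-ep$ is therefore a square in $\bQ_q$.

(2) Let $h$ be the absolute logarithmic Weil height and $h_F$ the stable Faltings height. As $g(z)$ is not a unit at $w$,
\[\log p\le[\bQ(z):\bQ]\,h(g(z))\le\#Z(m)\,h(g(z)).\]
By \eqref{eq:degree} it suffices to prove $h(g(z))\ll m^\eps$. The completion of $X_0$ has a finite map to the Satake compactification of the moduli space of principally polarized abelian surfaces. Faltings' comparison of $h_F$ with an ample height on that space \cite[\S3]{Fal} gives $h(g(z))\ll\max(1,h_F(A_z))$.

Put $K=\bQ(\sqrt{-m})$. The period lattice of $A_z$ is stable under scalar multiplication by $\sqrt{-m}$. It has index $m^{O(1)}$ in the $\cO_K$-module it generates, and this module is a sum of two fractional ideals. So $A_z$, as an abelian surface, has an isogeny of degree $m^{O(1)}$ to a product $E_1\times E_2$ of curves with CM by $\cO_K$. Therefore
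\[h_F(A_z)\le h_F(E_1)+h_F(E_2)+O(\log m).\]
The Chowla--Selberg formula gives $h_F(E_i)\ll\log m+|L'(1,\chi_K)/L(1,\chi_K)|$, which is $O(m^\eps)$ by Siegel's theorem.

(3) By \eqref{eq:meet} there are $O(1)$ possibilities for the maximal order $\mathcal R=\End_\Lambda(\bar A_z)$ once $p$ is given. It is ramified at $p$, so $\varphi_0=\varphi/p^{(f-1)/2}$ belongs to $\mathcal R$ and has norm $ep$. There are at most $\prod_{\ell\mid e}(\ell+1)$ left ideals of norm $ep$, and $\#\mathcal R^\times\le24$. So there are $O(1)$ possibilities for $\varphi_0$.

The elements of $\mathcal R$ that anticommute with $\varphi_0$ form a lattice of rank two containing $\bar v$. Its rational span is $\bQ(\varphi_0)\bar v$, and $\varphi_0^2=-ep$. Its norm form thus represents $m$ and has discriminant in $-ep\,\bQ^{\times2}$.
\end{proof}

\subsection{The number of cycles giving the same prime}

Fix a choice of $p(m)$ for each $m$ as in Proposition \ref{prop:prime}. The following bound is in the spirit of Kaneko's inequality \cite{Kan} for two quadratic orders in a supersingular endomorphism ring.

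\begin{lemma}\label{lem:multiplicity}
Let $m_0$ be a product of $k$ distinct primes, let $p$ be a prime, and let $U\ge1$. The number of squarefree $n\le U$ for which $p(m_1m_0n)$ is defined and equal to $p$ is
\[\ll2^k\left(1+\frac U{\sqrt p}\right),\]
uniformly in $m_0$, $p$ and $U$.
\end{lemma}

\begin{proof}
Let $Q$ be one of the forms of Proposition \ref{prop:prime}(3). The zero set of a binary quadratic form over a field is a union of at most two subspaces. So the vectors with $m_0\mid Q(v)$ form a union of at most $2^k$ lattices. On each of them $Q/m_0$ is an integral form. Its discriminant still has odd valuation at $p$, and so has absolute value at least $p$. In coordinates for this lattice, the ellipse $Q/m_0\le m_1U$ has area $O(U/\sqrt p)$.

An ellipse of area $V$ centred at the origin contains $O(1+V)$ primitive vectors. Indeed, either its lattice points are collinear or there are $O(V)$ of them. Finally, the multiples of one primitive vector represent $m_1n$ for at most one squarefree $n$.
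\end{proof}

\section{Choice of the auxiliary primes}

In this section we construct an integer $m_0$ whose prime factors exclude a given set of small primes, through Proposition \ref{prop:prime}(1). Their angles must also be suitable for Lemma \ref{lem:negative}.

\subsection{Primes with prescribed angle}

Put $R_0=8\Delta N$. Let $I\subset\bR$ be an open interval of length $\delta$. If $d>1$, put $F=\bQ(\sqrt d)$ and $\mu=\delta$. Let $\cQ(I,z)$ be the set of primes in $[z,2z]$ of the form $\alpha\alpha'$, where $\alpha\in1+R_0\cO_F$ is totally positive, $\alpha'$ is its conjugate, and $\frac12\log(\alpha/\alpha')\in I$. Such an $\alpha$ lies in $\bZ[\sqrt d]$, so these primes have an angle in $I$.

If $d=1$, put $F=\bQ$ and $\mu=1$, and let $\cQ(I,z)$ be the set of all primes in $[z,2z]$ that are $1$ modulo $R_0$. In both cases the elements of $\cQ(I,z)$ are $1$ modulo $R_0$.

\begin{lemma}\label{lem:sector}
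There is a constant $C_0$ such that the following hold uniformly in $I$, for all sufficiently small $\delta$.
\begin{enumerate}
\item If $z\ge\delta^{-C_0}$, then $\#\cQ(I,z)\asymp\mu z/\log z$.
\item If $p\nmid R_0$ is prime and $z\ge(p/\delta)^{C_0}$, then $\leg\ell p=-1$ for $\gg\mu z/\log z$ primes $\ell\in\cQ(I,z)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We follow Gallagher's method \cite{Gal}. Consider the Hecke characters of the fixed field $F$ that are trivial on the diagonal $\bR_{>0}$ and have analytic conductor $Q^{O(1)}$. We need two facts about the zeros $\rho=\beta+i\gamma$ of their $L$-functions with $|\gamma|\le Q$. First, $\beta\le1-c_1/\log Q$, except possibly for one real zero of each real character \cite[Theorem 5.10]{IK}. Second, the total number of these zeros with $\beta\ge\sigma$ is $O(Q^{c_2(1-\sigma)})$. This is the case $\mathrm{GL}_1$ of the log-free zero density estimate of \cite{TZ}. Partial summation then gives
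\begin{equation}\label{eq:zeros}
\sum_{\rho\text{ not exceptional}}z^{\beta-1}\ll\exp\left(-c_3\frac{\log z}{\log Q}\right)\qquad(z\ge Q^{2c_2}).
\end{equation}

Let $\cC$ be the quotient of the id\`ele class group of $F$ by the diagonal $\bR_{>0}$ and by the finite unit id\`eles that are $1$ modulo $R_0$. Its group of components is the narrow ray class group modulo $R_0$. If $d>1$, its identity component is a circle. We identify this circle with a quotient of $\bR$ so that an ideal $(\alpha)$, with $\alpha\equiv1\pmod{R_0}$ totally positive, has class $\frac12\log(\alpha/\alpha')$.

If $d>1$, let $0\le W\le1$ be a fixed smooth bump function, rescaled so as to be supported on the image of $I$ in this circle. If $d=1$, let $W$ be the indicator function of the identity. Expand $W=\sum_\lambda\widehat W(\lambda)\lambda$ in characters of $\cC$. Then
\[|\widehat W(\lambda)|\le\widehat W(1)\asymp\mu,\qquad\sum_\lambda|\widehat W(\lambda)|\ll1.\]
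Real characters are trivial on the identity component, so they have $\widehat W(\lambda)=\widehat W(1)$. Put $Q=(p/\delta)^2$, with $p=1$ in case (1). The characters whose frequency on the circle exceeds $Q$ have total weight $O(\delta^2)$.

Fix a smooth nonzero function $0\le V\le1$ supported in $[1,2]$, with Mellin transform $\widetilde V$. Let $\chi$ be trivial, or let $\chi(\fa)=\leg{\Nm\fa}p$. Write $\Lambda_F$ for the von Mangoldt function of $F$, and put
\[S(\chi)=\sum_{(\fa,R_0)=1}\Lambda_F(\fa)\chi(\fa)W(\fa)V(\Nm\fa/z).\]
For $C_0$ large, the explicit formula gives
\[S(\chi)=\sum_\lambda\widehat W(\lambda)\Big(\mathbf 1_{\lambda\chi=1}\widetilde V(1)z-\sum_\rho\widetilde V(\rho)z^\rho\Big)+O(\delta^2z).\]
Here $\lambda$ has frequency at most $Q$, and $\rho$ runs over the nontrivial zeros of $L(s,\lambda\chi)$ with $|\gamma|\le Q$. By \eqref{eq:zeros}, the nonexceptional zeros and the error term together contribute at most $\frac14\widehat W(1)\widetilde V(1)z$ in absolute value, if $C_0$ is large and $\delta$ is small.

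The real characters of $\cC$ form a fixed finite set. After decreasing $c_1$, there are therefore no exceptional zeros when $\chi=1$. Thus $S(1)\ge\frac34\widehat W(1)\widetilde V(1)z$.

If $\chi\ne1$, then $\lambda\chi$ is ramified above $p$, so there is no main term. An exceptional zero $\beta$ can occur only for real $\lambda$, and it contributes $-\widehat W(1)\widetilde V(\beta)z^\beta<0$. Thus $S(\chi)\le\frac14\widehat W(1)\widetilde V(1)z$.

Both $S(1)$ and $S(1)-S(\chi)$ are therefore $\gg\mu z$. Ideals whose norm is not prime contribute $O(\sqrt z\log z)$, and each rational prime comes from at most two ideals. This proves the two lower bounds. The upper bound in (1) follows in the same way with smooth majorants in place of $W$ and $V$.
\end{proof}

\subsection{Excluding a set of primes}

The next lemma uses the large sieve in the way Linnik did for the least quadratic nonresidue; see \cite[Chapter 7]{IK}.

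\begin{lemma}\label{lem:sift}
There is a constant $C_1$ with the following property. Let $Y$ be large, let $\delta=(\log Y)^{-2}$, and let $2\le s\le Y$. Let $S$ be a set of at most $s$ primes $p\le Y$ not dividing $R_0$. Then there is a product $m_0=q_1\cdots q_k$ of $k\ge1$ distinct primes such that:
\begin{enumerate}
\item each $q_i$ lies in $\cQ((\delta,2\delta),z_i)$ for some $z_i\ge\log Y$;
\item for each $p\in S$ there is an $i$ with $\leg{q_i}p=-1$;
\item $2^k\le s^{C_1}$ and $\log m_0\ll(\log Y)(\log_2Y)^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $S$ is nonempty. Let $S'\subset S$ have $n\ge1$ elements. We claim that there is a prime $q$ as in (1) with $\leg qp=-1$ for at least $c_4n$ primes $p\in S'$, where $0<c_4<1$ is a constant, and with
\begin{equation}\label{eq:cost}
\log q\ll\frac{(\log Y)(\log_2Y)}{\log 2n}.
\end{equation}

Put $C_2=\max(C_0,12)$. If $n\le(\log Y)^{C_2}$, take $z=(Y/\delta)^{C_0}$. By Lemma \ref{lem:sector}, for each $p\in S'$ a fixed positive proportion of $\cQ((\delta,2\delta),z)$ consists of nonresidues modulo $p$. The claim follows by averaging.

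If $n>(\log Y)^{C_2}$, put
\[j=\left\lfloor\frac{\log n}{C_2\log_2Y}\right\rfloor,\qquad z=Y^{2/j},\qquad\cQ=\cQ((\delta,2\delta),z).\]
Then $1\le j\le\log Y$, and the primes of $\cQ$ satisfy \eqref{eq:cost}. Since $n\le Y$ we have $z\ge\delta^{-C_2}$, so $\#\cQ\ge z/(\log Y)^4$ by Lemma \ref{lem:sector}. The multiplicative large sieve, applied to the $j$-th power of the sum over $\cQ$, gives
\[\sum_{p\in S'}\Big|\sum_{q\in\cQ}\leg qp\Big|^{2j}\le\big(Y^2+(2z)^j\big)\,j!\,(\#\cQ)^j\le2(2zj\,\#\cQ)^j.\]
The number of $p$ for which the inner sum is at least $\#\cQ/2$ is therefore at most
\[2\left(\frac{8zj}{\#\cQ}\right)^j\le(\log Y)^{6j}\le n^{1/2}\le\frac n2.\]
For each remaining $p$, at least a fifth of $\cQ$ consists of nonresidues. Averaging again proves the claim.

Apply the claim repeatedly, each time deleting the primes $p$ with $\leg qp=-1$, until none is left. A prime $q$ used earlier would delete nothing, so the $q_i$ are distinct. The number $n_i$ of primes present before the $i$-th step satisfies $n_i\ge(1-c_4)^{-(k-i)}$. Hence $k\ll\log s$ and
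\[\sum_{i=1}^k\frac1{\log2n_i}\ll\log2k\ll\log_2Y.\]
Together with \eqref{eq:cost}, this gives (3).
\end{proof}

\begin{lemma}\label{lem:many}
Let $Y$, $\delta$ and $m_0$ be as in Lemma \ref{lem:sift}, and let $U\ge(m_0Y)^{10}$. Then $g(Z(m_1m_0n))<0$ for $\gg\delta U/(\log U)^2$ squarefree integers $n\le U$.
\end{lemma}

\begin{proof}
For $Y$ large, no $q_i$ divides $2\Delta Nm_1$.

Suppose that $d>1$. The $q_i$ have angles in $(\delta,2\delta)$. Their sum $T$ is $O(1/\log Y)$, so $2T<\eta$. Take for $n$ any prime in $\cQ(I,U/2)$, where $I=(t_*+T-\delta,t_*+T)$. Lemma \ref{lem:negative} applies with $\ell_0=n$, and Lemma \ref{lem:sector} gives $\gg\delta U/\log U$ choices.

Suppose that $d=1$, so that $\eta'=\infty$. Put $z=c_5(U/m_0)^{1/2}$ with a small constant $c_5>0$. Take $n=\ell\ell'$, where $\ell$ and $\ell'$ are primes with
\[z\le\ell'\le2z,\qquad\exp(2t_*-2\eta)<\frac{\ell}{m_0\ell'}<\exp(2t_*).\]
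Then $n\le U$, and $\ell>\ell'>2\Delta Nm_0m_1$ for $Y$ large. Lemma \ref{lem:negative} applies with $\ell_0=\ell$ and with $\eta$ in place of $\delta$. The prime number theorem gives $\gg m_0z^2/(\log U)^2\gg U/(\log U)^2$ choices.
\end{proof}

\section{Proof of main theorem}

Both parts of Theorem \ref{thm:main} come from the next proposition. It says that a shortage of superspecial primes at one scale forces the desired bound over a long range of later scales.

\begin{prop}\label{prop:scales}
Let $0<\eps<1$. There is a constant $C$ such that, if $x$ is large and $\pi_\Sigma(x)\le(\log x)^2$, then $\pi_\Sigma(y)\ge(\log y)^{2-\eps}$ for every $y$ with
\[C(\log_2x)(\log_3x)^2\le\log_2y\le\tfrac14\log x.\]
\end{prop}

\begin{proof}
Put
\[s=(\log x)^2,\qquad Y=s^{2C_1+8},\qquad U=(\log y)^{2-\eps/2}.\]
Then $Y\le x$ and $U\le\sqrt x$. Apply Lemma \ref{lem:sift} to the primes counted by $\pi_\Sigma(Y)$ that do not divide $R_0$. The resulting integer $m_0=q_1\cdots q_k$ has $\log m_0\ll(\log_2x)(\log_3x)^2$. So if $C$ is large enough,
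\begin{equation}\label{eq:small}
m_0Y\le U^{\eps/20}.
\end{equation}
We have $(\log U)^2\le s$ and $\delta\gg(\log s)^{-2}$. By Lemma \ref{lem:many}, there are at least $U/s^2$ squarefree $n\le U$ with $g(Z(m_1m_0n))<0$. For each of them put $p_n=p(m_1m_0n)$. This prime is counted by $\pi_\Sigma$.

First, $p_n\le y$. Indeed, Proposition \ref{prop:prime}(2) and \eqref{eq:small} give
\[\log p_n\ll(m_0U)^{1/2+\eps/20}\le(\log y)^{(1-\eps/4)(1+\eps/20)(1+\eps/10)},\]
and the last exponent is less than $1$.

Second, $p_n>Y$. Otherwise $\leg{q_i}{p_n}=-1$ for some $i$, since $p_n\notin\cB$. As $q_i\equiv1\pmod{8\Delta N}$, quadratic reciprocity gives $\leg{-ep_n}{q_i}=-1$ for every $e\in\cD$. This contradicts Proposition \ref{prop:prime}(1).

At most $s$ of the primes counted by $\pi_\Sigma$ lie in $(Y,x]$. By Lemma \ref{lem:multiplicity}, the number of $n$ with $p_n\le x$ is thus
\[\ll s\,2^k\left(1+\frac U{\sqrt Y}\right)\ll\frac U{s^3}.\]
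So $p_n>x$ for at least $U/(2s^2)$ values of $n$. Since $U\le\sqrt x$, the same lemma shows that each prime greater than $x$ occurs $O(2^k)$ times. Therefore
\[\pi_\Sigma(y)\gg\frac U{s^{C_1+2}}\ge U^{1-\eps/20}\ge(\log y)^{2-3\eps/5},\]
which suffices for large $x$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
(1) We may assume $\eps<1$. Let $\mathcal E$ be the set of $x$, beyond a large constant, with $\pi_\Sigma(x)<(\log x)^{2-\eps}$. Put $x_1=\inf\mathcal E$ and
\[x_{i+1}=\inf\{x\in\mathcal E:x>\exp(x_i^{1/4})\},\]
stopping if the set is empty. As $\pi_\Sigma$ is nondecreasing, $\pi_\Sigma(x_i)\le(\log x_i)^2$. Proposition \ref{prop:scales} shows that $\mathcal E$ is covered by the stated intervals.

In the coordinate $\log_3x$, the $i$-th interval starts at $T_i=\log_3x_i$ and has length $2\log T_i+\log C$. Also $T_{i+1}\ge\exp(T_i)-\log4$. So the total length within $[0,T]$ is $O(\log T)$.

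(2) Take $\eps=\frac12$ in Proposition \ref{prop:scales}. Given a large $y$, define $x\le y$ by
\[C(\log_2x)(\log_3x)^2=\log_2y.\]
Then $\log_2y\le\frac14\log x$. Either $\pi_\Sigma(y)\ge\pi_\Sigma(x)>(\log x)^2$, or the proposition gives $\pi_\Sigma(y)\ge(\log y)^{3/2}$. In both cases
\[\log\pi_\Sigma(y)\ge\log_2x\gg\frac{\log_2y}{(\log_3y)^2}.\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:special}]
Let $A$ be the Jacobian. If $A$ has CM, it is isogenous to the square of an elliptic curve with CM by a field $K$. The primes that are $-1$ modulo $q_1\cdots q_n\operatorname{disc}K$ are inert in $K$. So almost all of them have the required properties, whatever the $q_i$, and they have positive density.

Otherwise $\End(A)=\Lambda$. After a Galois conjugation, $A$ is isomorphic to its complex conjugate. Let $R$ be the least common multiple of $24$ and the integers $4e$ for $e\in\cD$. If $q\equiv\pm1\pmod R$, every element of $\cD$ is a unit and a square in $\bZ_q$. So Theorem \ref{thm:main} applies to $\Sigma=\{q_1,\dots,q_n\}$, and its splitting condition reads $\leg{-p}{q_i}=1$ for all $i$.

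If $L=\bQ$, every $A^\sigma$ is isomorphic to $A$ as an abelian surface. The two actions of $\Lambda$ then differ by an automorphism of $\Lambda$, which is conjugation by an element of $\Lambda$ whose norm divides $6$. Hence $\cD\subset\{1,2,3,6\}$ and $R=24$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:ell}]
The CM case is treated as above. Otherwise take $A=E^2$, for which $\cD=\{1\}$, and let $\Sigma$ be the set of prime divisors of $n$. This gives the first assertion. The only unit square modulo $24$ is $1$, which gives the second. Finally, if $-p$ is a unit square modulo the discriminant of an imaginary quadratic field, then $p$ is inert in that field. The last assertion follows from Deuring's criterion.
\end{proof}

\begin{rem}\label{rem:final}
Three stronger statements are not proved here.

First, we do not remove the exceptional intervals from Theorem \ref{thm:main}(1). Their length comes from the size of $m_0$ in Lemma \ref{lem:sift}. A power of $\log x$ for all $x$ would follow by this route if $m_0$ could be bounded by a power of $Y$. But the lemma may use about $\log Y$ distinct primes, and their product is larger than any fixed power of $Y$.

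Second, we impose only quadratic conditions, only at primes where $d$ is a square, and only with the sign given by Lemma \ref{lem:matrix}. For example, for an elliptic curve over $\bQ$ we obtain infinitely many supersingular $p\equiv\pm1\pmod5$, but we do not separate the two classes.

Third, the sign change in Lemma \ref{lem:jump} requires a real point. For $\Delta>1$ the field of moduli may be totally imaginary, but some Galois conjugate of $A$ must be isogenous to its complex conjugate. We prove nothing for the remaining surfaces.
\end{rem}

\end{document}
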